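\documentclass{amsproc}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{notation}{Notation}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fn}{\mathfrak n}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}

\begin{document}

\title[Absolute Differential Galois Groups]{The Absolute Differential Galois Groups are the Split Extensions of Absolute Galois Groups by Connected Projective Groups}
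\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be an algebraically closed field of characteristic zero. We prove that a proalgebraic group is the absolute differential Galois group of an ordinary differential field with constants $C$ if and only if it is a semidirect product of a connected projective group and the absolute Galois group of a field containing $C$. For two or more commuting derivations, we prove that the connected groups which occur are exactly the simply connected ones. In particular, every prounipotent group occurs.
\end{abstract}

\maketitle

\section*{Introduction}

We fix an algebraically closed field $C$ of characteristic zero. A proalgebraic group is an affine group scheme over $C$. For a differential field $F$ with constants $C$, we write $\Pi(F)$ for the differential Galois group of the compositum of all Picard--Vessiot extensions of $F$, and $\Gal(F)$ for the usual absolute Galois group. Magid \cite{mag} proved that, for every ordinary differential field $F$, the maximal prounipotent quotient of $\Pi(F)$ is free. So not every proalgebraic group is of the form $\Pi(F)$. We determine the ones that are. Our first main result, Theorem \ref{T:ordinary}, says that they are exactly the groups
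\[
P\rtimes \Gal(k),
\]
where $P$ is connected and projective, $k$ is a field containing $C$, and the action is arbitrary.

Here $P$ is \emph{projective} if homomorphisms from $P$ lift along surjections of proalgebraic groups. It is enough to test this on surjections of algebraic groups \cite[Proposition 4]{blmm}. We call a connected group \emph{simply connected} if any surjection onto it with connected source and finite kernel is an isomorphism. Both classes can be listed. As shown in Section \ref{S:groups}, the simply connected groups are those of the form
\begin{equation}\label{E:shape}
U\rtimes\Big(T(\Lambda)\times\prod_{i\in I}S_i\Big),
\end{equation}
where $U$ is prounipotent, $T(\Lambda)$ is the diagonalizable group whose character group is a $\mathbb Q$ vector space $\Lambda$, and the $S_i$ are simply connected almost simple algebraic groups. The connected projective groups are those for which $U$ is free.

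Which profinite groups are absolute Galois groups is a classical open problem. Since $\Gal(F)$ is the component group of $\Pi(F)$, the differential problem contains it, for fields containing $C$. Theorem \ref{T:ordinary} shows that nothing else remains. It also yields differential versions of two theorems of field theory. Every projective proalgebraic group is some $\Pi(F)$ (Corollary \ref{C:projective}), as Lubotzky and van den Dries \cite{ld} proved for profinite groups. And, in analogy with the Artin--Schreier theorem, the only algebraic groups of the form $\Pi(F)$ are $S$ and $S\times\mathbb G_a$ with $S$ connected, semisimple and simply connected (Corollary \ref{C:AS}).

Our second main result, Theorem \ref{T:partial}, concerns fields with $m\geq 2$ commuting derivations. It says that the identity components of their absolute groups are exactly the groups \eqref{E:shape}, now with no condition at all on $U$. Thus with two derivations every prounipotent group is an absolute differential Galois group, and no part of Magid's restriction survives. For $m\geq 2$ we do not classify the disconnected groups. Proposition \ref{P:example} shows that they are subject to further restrictions.

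To realize a group $G$, we first realize it by some Picard--Vessiot extension and then enlarge the base field until no other extensions are left. A larger Picard--Vessiot extension, with group $H$, can be removed by passing to the fixed field of a section of $H\to G$. This is the idea of \cite{ld}, and Theorem \ref{T:sections} carries it out for the groups $P\rtimes\Gal(k)$. When $U$ is not free, sections need not exist. In that case we first realize $G$ over a field on which an infinite dimensional Lie algebra acts, using iterated Puiseux series. We then show that two generic derivations have the same differential modules as the whole Lie algebra.

Earlier determinations of $\Pi(F)$ concern particular fields: Laurent series fields \cite[Chapter 10]{ps}, and function fields of one variable. For the latter, Matzat's conjecture that $\Pi(F)$ is free in the sense of \cite{w} was proved by Feng and Wibmer \cite{fw}, following Bachmayr, Harbater, Hartmann and Wibmer \cite{bhhw1,bhhw2}. Bell and Wibmer \cite{bw} treat a regular singular analogue. For arbitrary $F$, the closest result we know is \cite{mag}. Several of our tools are borrowed. Lifting a differential equation through the Lie algebra is Kovacic's method \cite{k}, and generic equations go back to Goldman \cite{g}. The splitting of $\Pi(F)\to\Gal(F)$ rests on a theorem of Chernousov, Gille and Reichstein \cite{cgr}. Proposition \ref{P:generic} is a nonlinear form of the exactness of the horizontal complex on a jet space (compare \cite{v,mar}), and Lemma \ref{L:puiseux} adapts the Levelt--Turrittin method \cite[Chapter 3]{ps}.

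\section{Torsors and Sections}\label{S:torsors}

Section \ref{S:partial} uses fields with noncommuting derivations, so we allow them from the start.

\begin{notation}\label{N:fields}
Let $\fl$ be an inverse limit of finite dimensional Lie algebras over $C$, and let $W$ be its continuous dual. An \emph{$\fl$-field} is a field $K\supseteq C$ on which $\fl$ acts by $C$ linear derivations, each element of $K$ being annihilated by an open ideal of $\fl$. A \emph{module} over $K$ is a finite dimensional $K$ vector space with an action of $\fl$ satisfying the Leibniz rule and the same finiteness condition. The modules form a tensor category $\Mod(K)$. Fields with $m$ commuting derivations are the case $\fl=C^m$.

We write $\cA^\bullet(K)=K\otimes_C\bigwedge^\bullet W$ for the Chevalley--Eilenberg complex, with differential $d$, and $H^i(K,M)$ for the cohomology of $M\otimes_C\bigwedge^\bullet W$. For $i=0,1$ this is $\operatorname{Ext}^i(K,M)$. A basis $(b_j)$ of $M$ gives a \emph{connection matrix} $\omega$ with entries in $\cA^1(K)$, defined by $\xi b_j=\sum_i\omega_{ij}(\xi)b_i$. The matrices which arise are the \emph{flat} ones, those with $d\omega+\omega\wedge\omega=0$.
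\end{notation}

Picard--Vessiot theory holds for $\fl$-fields $K$ with constants $C$; see \cite{amt}, applied to the enveloping algebra of $\fl$. We use it in the following form. A \emph{differential $G$-torsor} is a $G$-torsor $\Spec R$ over $K$, together with an extension to $R$ of the action of $\fl$ which commutes with $G$ and satisfies the finiteness condition.
\begin{enumerate}
\item[(a)] $\Mod(K)$ is tannakian with group $\Pi(K)$. For algebraic $G$, isomorphism classes of differential $G$-torsors correspond to conjugacy classes of homomorphisms $\Pi(K)\to G$, compatibly with push-out.
\item[(b)] If $R$ is a domain whose fraction field has constants $C$, then $R$ is a Picard--Vessiot ring with group $G$, and we call it a \emph{Picard--Vessiot torsor}. It \emph{splits} a module $M$ if $R\otimes_KM$ has a basis annihilated by $\fl$. If it splits every module, then $\Pi(K)\cong G$, and $V\mapsto(R\otimes_CV)^G$ is an equivalence $\Rep(G)\to\Mod(K)$.
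\item[(c)] The compositum of a Picard--Vessiot torsor with group $G$ and the Picard--Vessiot ring of a module $M$ is a Picard--Vessiot torsor. Its group is a fibre product $G\times_BA$ of surjections, where $A$ is the algebraic Galois group of $M$.
\end{enumerate}
The action of $\fl$ extends uniquely to algebraic extensions, which have no new constants. The component group of $\Pi(K)$ is $\Gal(K)$. The identity component is $\Pi(\overline K)$, because every module over $\overline K$ is a direct summand of one defined over $K$.

The next two lemmas do not involve derivations.

\begin{lemma}\label{L:reduction}
Let $H$ be a proalgebraic group and $X$ an $H$-torsor over a field $K\supseteq C$. There are a profinite closed subgroup $H'\leq H$ and a closed $H'$-stable subscheme $X'\subseteq X$ such that $X'$ is the spectrum of a Galois field extension of $K$ with group $H'$.
\end{lemma}

\begin{proof}
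Consider the pairs $(H',X')$, where $H'$ is a closed subgroup and $X'$ is a closed subscheme which is an $H'$-torsor. The intersection of a chain of pairs is again a pair: its coordinate ring is a direct limit of nonzero rings, and the isomorphisms $H'\times X'\to X'\times X'$ pass to the limit. Take a minimal pair.

Let $B$ be an algebraic quotient of $H'$ and $X_B$ the corresponding quotient of $X'$. By minimality, $X_B$ has no reduction to a proper closed subgroup of $B$, since its preimage would give a smaller pair. By \cite[Theorem 1.1(a)]{cgr}, every algebraic group $B$ over $C$ has a finite subgroup $S$ such that $H^1(K,S)\to H^1(K,B)$ is surjective. Hence $B$ is finite. Moreover $X_B$ is connected, since a component is a reduction to its stabilizer. The lemma follows on passing to the limit over $B$.
\end{proof}

\begin{lemma}\label{L:place}
Let $K'\supseteq K$ be either a purely transcendental extension or the function field of a smooth integral $K$ variety with a rational point. Then $K'$ has an algebraic extension $K''$ such that $K''\otimes_K\overline K$ is an algebraic closure of $K''$.
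\end{lemma}

\begin{proof}
Order lexicographically the monomials in a transcendence basis, or in a regular system of parameters at the point. This gives a valuation on $K'$ which is trivial on $K$ and has residue field $K$. Let $K''$ be a maximal algebraic extension of this valued field with residue field $K$. It is henselian and its value group is divisible. The residue characteristic is zero, so all its finite extensions are unramified, and hence come from finite extensions of $K$.
\end{proof}

\begin{notation}\label{N:standard}
Let $G=P\rtimes\Gamma$, with $P$ connected and $\Gamma$ profinite. A differential $G$-torsor $\Spec R$ over $K$ is \emph{standard} if there is an identification $\Gamma=\Gal(K)$ for which, as an algebra with $G$ action,
\[
R=\overline K\otimes_CC[P].
\]
Here $P$ acts by left translation, and $\Gamma$ acts on both factors, on the second by conjugation. Evaluation at $1\in P$ exhibits the $\Gamma$-torsor $\Spec\overline K$ as a closed subscheme of $\Spec R$.
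\end{notation}

\begin{theorem}\label{T:sections}
Let $K$ be an $\fl$-field with constants $C$, and let $R$ be a Picard--Vessiot torsor over $K$ with group $G$. Assume that either
\begin{enumerate}
\item $G$ is projective; or
\item $G=P\rtimes\Gamma$ with $P$ connected and projective, and $R$ is standard.
\end{enumerate}
Then there is an $\fl$-field $F\supseteq K$ such that $F\otimes_KR$ is a Picard--Vessiot torsor which splits every module over $F$. In particular $\Pi(F)\cong G$.
\end{theorem}

\begin{proof}
Call an extension $K'\supseteq K$ \emph{admissible} if $K'\otimes_KR$ is a Picard--Vessiot torsor and, in case (2), $K'\otimes_K\overline K$ is an algebraic closure of $K'$. The hypotheses then hold over $K'$. The union of a chain of admissible extensions is admissible.

It suffices to show that any one module $M$ over $K$ is split after an admissible extension. Indeed, by well ordering the modules over $K$ and taking unions at limit stages, we then get an admissible $K^{(1)}$ over which they are all split. Repeating gives $K^{(1)}\subseteq K^{(2)}\subseteq\cdots$. Every module over $F=\bigcup K^{(n)}$ is defined over some $K^{(n)}$, so $F$ is as required.

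Let $R'$ be the compositum of $R$ and the Picard--Vessiot ring of $M$. Its group is $H=G\times_BA$, and the kernel $N$ of $H\to G$ is algebraic. We choose a section $\sigma:G\to H$ as follows. In case (1), any section will do. In case (2), the preimage in $\Spec R'$ of $\Spec\overline K\subseteq\Spec R$ is a torsor under the preimage of $\Gamma$ in $H$. Lemma \ref{L:reduction} reduces it to a profinite group $\Gamma'$ and a Galois extension $L$ of $K$. The projection to $\Spec\overline K$ gives an equivariant embedding $\overline K\to L$. So $L=\overline K$, and $\Gamma'\to\Gamma$ is an isomorphism. By Propositions \ref{P:lifting} and \ref{P:projective} below, the inverse of this isomorphism extends to a section $\sigma$.

Put $S=(R')^{\sigma(G)}$. We have $H=N\rtimes\sigma(G)$ and $R=(R')^N$. After extending scalars to a field which trivializes $\Spec R'$, the map
\[
S\otimes_KR\to R'
\]
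becomes an isomorphism and $\Spec S$ becomes $N$. Hence the map is an isomorphism, and $\Spec S$ is a smooth variety. It is integral because $R'$ is a domain. Let $K'$ be its function field. Then $K'\otimes_KR$ is a localization of $R'$, so it is a Picard--Vessiot torsor and it splits $M$. This settles case (1).

In case (2), the $\Gamma'$ equivariant homomorphism $R'\to\overline K$ maps $S$ into $K$, because $\Gamma'\leq\sigma(G)$. So $\Spec S$ has a rational point. Take $K''\supseteq K'$ as in Lemma \ref{L:place}. Then $K''\otimes_KR=\overline{K''}\otimes_CC[P]$ is a domain. Its fraction field is algebraic over that of $R'$, and so has constants $C$. Thus $K''$ is admissible, and $M$ is split over it.
\end{proof}

\section{One Derivation}\label{S:ordinary}

We begin with the necessary conditions, for any number of derivations.

\begin{proposition}\label{P:necessary}
Let $F$ be a field with $m\geq1$ commuting derivations and constants $C$. Then $\Pi(F)\cong\Pi(\overline F)\rtimes\Gal(F)$, and $\Pi(\overline F)$ is simply connected. If $m=1$, then $\Pi(\overline F)$ is projective.
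\end{proposition}

\begin{proof}
Apply Lemma \ref{L:reduction} to the Picard--Vessiot torsor with group $\Pi(F)$. We get a profinite subgroup $H'$ and a Galois extension $L$ with group $H'$. The quotient of the torsor by the identity component is $\Spec\overline F$, so there is an equivariant embedding $\overline F\to L$. Therefore $H'\to\Gal(F)$ is an isomorphism, which is the first assertion.

Now let $F$ be algebraically closed, $\alpha:A\to B$ a surjection of algebraic groups, and $f:\Pi(F)\to B$ a homomorphism. The $B$-torsor underlying $f$ is trivial. Its differential structure is therefore given by elements $a_1,\dots,a_m$ of $F\otimes\Lie(B)$ satisfying the integrability conditions. If $m=1$ there are no conditions. If $\alpha$ has finite kernel, then $\Lie(A)=\Lie(B)$. In either case the $a_i$ lift to an integrable family in $F\otimes\Lie(A)$. This defines $\phi:\Pi(F)\to A$ with $\alpha\circ\phi$ conjugate to $f$, and a conjugate of $\phi$ lifts $f$. The remaining assertions follow, using Proposition \ref{P:simply} for simple connectedness.
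\end{proof}

To apply Theorem \ref{T:sections} we need a standard torsor to start from. It will be built from jets, which are used again in Section \ref{S:partial}.

\begin{notation}\label{N:jets}
Let $P$ be a connected proalgebraic group and $m\geq1$. Its \emph{jet scheme} $J$ is the affine scheme whose points in a $C$ algebra $E$ are $P(E[[t_1,\dots,t_m]])$. The universal point sends $f\in C[P]$ to a series $\sum_\nu f^{(\nu)}t^\nu/\nu!$, where $\nu\in\mathbb N^m$, and the $f^{(\nu)}$ generate $C[J]$. The rules $D_if^{(\nu)}=f^{(\nu+e_i)}$ define commuting derivations of $C[J]$. They commute with left translation by $P$ and with automorphisms of $P$.

We have $J=P\times Y$, where $Y$ is the kernel of evaluation at $t=0$. The exponential map identifies $C[Y]$ with the symmetric algebra on a direct sum of copies of $\Lie(P)^*$, one for each $\nu\neq0$. This identification respects automorphisms of $P$.

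Let $(\theta_a)$ be a basis of the left invariant $1$-forms on $P$, pulled back to $J$. Let $\cL_i$ be the Lie derivative along $D_i$, and put $\cL^\nu=\prod_i\cL_i^{\nu_i}$.
\end{notation}

\begin{lemma}\label{L:jets}
The forms $\cL^\nu\theta_a$ are a basis of the $C[J]$ module $\Omega^1_{C[J]/C}$.
\end{lemma}

\begin{proof}
Let $E$ be a $C[J]$ module. A derivation $\delta:C[J]\to E$ is the same as a lift of the universal point to $P((C[J]\oplus E)[[t]])$, that is, a derivation $C[P]\to E[[t]]$. The latter is determined by its values on the $\theta_a$, and these are arbitrary. By the Leibniz rule, the value on $\theta_a$ is $\sum_\nu\langle\delta,\cL^\nu\theta_a\rangle t^\nu/\nu!$. So $\delta$ is determined by the elements $\langle\delta,\cL^\nu\theta_a\rangle$, and these can be prescribed freely.
\end{proof}

\begin{proposition}\label{P:start}
Let $G=P\rtimes\Gamma$, where $P$ is connected and $\Gamma=\Gal(k)$ for a field $k\supseteq C$. There is an ordinary differential field $K\supseteq k$ with constants $C$ which has a standard Picard--Vessiot torsor with group $G$.
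\end{proposition}

\begin{proof}
For each element $b$ of a transcendence basis of $k$ over $C$, adjoin indeterminates $b',b'',\dots$ to $k$. The resulting field $k'$ has a unique derivation $D$ over $C$ with $Db=b'$, $Db'=b''$, and so on. Using Notation \ref{N:jets} with $m=1$, form the differential ring
\[
E=(\overline k\otimes_kk')\otimes_CC[J]=(\overline k\otimes_kk')\otimes_CC[Y]\otimes_CC[P].
\]
Let $P$ act on $J$ by left translation. Let $\Gamma$ act on $\overline k$ in the natural way and on $J$ by conjugation. This defines an action of $G$ on $E$ which commutes with $D$.

The action of $\Gamma$ on the polynomial generators of $C[Y]$ is linear and discrete. By Galois descent, $E^G$ is a polynomial ring over $k'$, and $E=\overline k\otimes_kE^G\otimes_CC[P]$. The fraction field of $E^G$ is thus purely transcendental over $k$. Lemma \ref{L:place} provides an algebraic extension $K$ of it with $\overline K=\overline k\otimes_kK$. Then
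\[
R=K\otimes_{E^G}E=\overline K\otimes_CC[P]
\]
is a standard differential $G$-torsor and a domain.

The fraction field of $R$ is algebraic over that of $E$. By Lemma \ref{L:jets}, its K\"ahler differentials over $C$ have the basis $\cL^n(db)$, $\cL^n\theta_a$ $(n\geq0)$, where $\cL$ is the Lie derivative along $D$. Since $\cL$ raises the largest $n$ occurring in a nonzero form, it is injective. If $Dh=0$, then $\cL(dh)=d(Dh)=0$. So $dh=0$ and $h\in C$.
\end{proof}

\begin{theorem}\label{T:ordinary}
A proalgebraic group $G$ is isomorphic to $\Pi(F)$ for some ordinary differential field $F$ with constants $C$ if and only if $G\cong P\rtimes\Gamma$, where $P$ is connected and projective and $\Gamma$ is the absolute Galois group of a field containing $C$.
\end{theorem}

\begin{proof}
Necessity is Proposition \ref{P:necessary}. For sufficiency, apply Theorem \ref{T:sections}(2) to the torsor of Proposition \ref{P:start}.
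\end{proof}

A homomorphism from $P\rtimes\Gamma$ to a unipotent group is trivial on $\Gamma$, so by Proposition \ref{P:lifting} it lifts along any surjection of unipotent groups. This recovers the projectivity theorem of \cite{mag}. We can also describe the projective case completely.

\begin{corollary}\label{C:projective}
For an ordinary differential field $F$ with constants $C$, the group $\Pi(F)$ is projective if and only if $\Gal(F)$ is a projective profinite group. Every projective proalgebraic group is isomorphic to such a $\Pi(F)$. In particular this holds for free proalgebraic groups and for free prounipotent groups, on sets of any cardinality.
\end{corollary}

\begin{proof}
Homomorphisms from $\Pi(F)$ to finite groups factor through $\Gal(F)$, which gives one implication. Conversely, write $\Pi(F)=P\rtimes\Gamma$ with $\Gamma=\Gal(F)$ projective. Let $\alpha:A\to B$ be a surjection of algebraic groups and $f:\Pi(F)\to B$ a homomorphism. The group $f(\Gamma)$ is finite. Every algebraic group has a finite subgroup meeting all its components \cite[Lemme 5.11]{bs}, so some finite subgroup of $A$ maps onto $f(\Gamma)$. Thus $f|_\Gamma$ lifts to $A$, and so does $f$ by Proposition \ref{P:lifting}.

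Now let $G$ be projective. Embed it as a closed subgroup of a product $H$ of general linear groups. Proposition \ref{P:start}, with $k=C$, gives a Picard--Vessiot extension with group $H$. Over the fixed field of $G$ it has group $G$, and Theorem \ref{T:sections}(1) applies. Free proalgebraic groups are projective, as one sees by lifting generators, and free prounipotent groups are projective by Proposition \ref{P:projective}.
\end{proof}

\begin{corollary}\label{C:AS}
An algebraic group is the absolute differential Galois group of an ordinary differential field with constants $C$ if and only if it is $S$ or $S\times\mathbb G_a$, with $S$ connected, semisimple and simply connected (possibly trivial).
\end{corollary}

\begin{proof}
A finite absolute Galois group of a field containing $\sqrt{-1}$ is trivial, by the Artin--Schreier theorem. So the groups in question are the algebraic groups \eqref{E:shape} with $U$ free. Finite type forces $\Lambda=0$, $I$ finite, and $U$ of rank at most one. Finally, a connected semisimple group acts trivially on $\mathbb G_a$.
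\end{proof}

\section{Several Derivations}\label{S:partial}

In this section $m\geq2$, and $G$ is a connected, simply connected proalgebraic group with Lie algebra $\fg$. We first reduce the realization of $G$ to a problem about $\fl$-fields.

\begin{notation}\label{N:generic}
Use Notation \ref{N:jets} with $P=G$, and write $C[Y]$ as a polynomial ring in variables $y_j$. Let $x_1,\dots,x_m$ be further variables and $F_0=C(x,y)$. Let $\fa$ be the abelian Lie algebra which is the product of the lines $C\,\partial/\partial x_i$ and $C\,\partial/\partial y_j$, and put
\[
\fl=\fg\times\fa.
\]
We make $F_0$ an $\fl$-field by letting $\fg$ act trivially. Then $\cA^\bullet(F_0)$ is the complex of left $G$ invariant differential forms on $\mathbb A^m\times J$, with coefficients extended from $C[x,y]$ to $F_0$.

The vector fields $\partial/\partial x_i+D_i$ are invariant and commute. Contraction with them defines antiderivations $\iota_i$ of $\cA^\bullet(F_0)$. For any $\fl$-field $F\supseteq F_0$, we extend the $\iota_i$ to $\cA^\bullet(F)$ by $F$ linearity and put $\cL_i=d\iota_i+\iota_id$. This agrees with the previous notation on forms coming from $J$. The restriction of $\cL_i$ to $F$ is a derivation $\partial_i$, and $\partial_ix_j=\delta_{ij}$.
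\end{notation}

The commutator $[\cL_i,\iota_j]$ is an $F$ linear antiderivation which vanishes on $\cA^1(F_0)$, so it is zero. Since $\cL_i$ also commutes with $d$, the $\cL_i$ commute with each other. Write $F_\Delta$ for the field $F$ with the commuting derivations $\partial_1,\dots,\partial_m$.

\begin{proposition}\label{P:generic}
For every $\fl$-field $F\supseteq F_0$, the assignment $\omega\mapsto(\iota_1\omega,\dots,\iota_m\omega)$ on connection matrices defines a tensor equivalence $\Mod(F)\to\Mod(F_\Delta)$. In particular $F$ and $F_\Delta$ have the same constants.
\end{proposition}

\begin{proof}
Let $\cN\subseteq\cA^1(F)$ be the common kernel of the $\iota_i$. It is a complement to the span of the $dx_i$, and the $p$-forms killed by all $\iota_i$ are those in $\bigwedge^p\cN$. By Lemma \ref{L:jets}, $\cN$ has the basis
\[
\cL^\nu\Big(\theta_a-\sum_j(\iota_j\theta_a)\,dx_j\Big).
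\]
For a module $M$ over $F_\Delta$, the derivation $\partial_i$ acts on $M\otimes\cN$ and on $M\otimes\cN\otimes\cN$ by an operator $\nabla_i$, using $\cL_i$ on $\cN$. We need two facts.
\begin{enumerate}
\item[(i)] $\nabla_1$ is injective on both spaces.
\item[(ii)] If $\Phi_1,\dots,\Phi_m\in M\otimes\cN$ satisfy $\nabla_i\Phi_j=\nabla_j\Phi_i$ for all $i,j$, then there is a $\Psi\in M\otimes\cN$ with $\Phi_i=\nabla_i\Psi$ for all $i$.
\end{enumerate}
Filter $\cN$ by $|\nu|$. The associated graded space of $M\otimes\cN$ is a free $F[z_1,\dots,z_m]$ module on which $\nabla_i$ acts as $z_i$. That of $M\otimes\cN\otimes\cN$ is a free $F[z,z']$ module on which $\nabla_i$ acts as $z_i+z_i'$. This proves (i). In (ii), let $\varphi_i$ be the components of the $\Phi_i$ in the highest degree that occurs. Then $z_i\varphi_j=z_j\varphi_i$. Because $m\geq2$, this forces $\varphi_i=z_i\psi$ for a single $\psi$. Subtracting $\nabla_i$ of a lift of $\psi$ lowers the degree, and (ii) follows by induction.

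For any square matrix $\omega$ over $\cA^1(F)$, put $a_i=\iota_i\omega$ and $\Phi=d\omega+\omega\wedge\omega$. On matrices of forms let $\nabla_i=\cL_i+\ad a_i$. Then
\begin{equation}\label{E:curvature}
\iota_i\Phi=\nabla_i\omega-da_i,\qquad
\iota_j\iota_i\Phi=\partial_ia_j-\partial_ja_i+[a_i,a_j].
\end{equation}
So $(a_i)$ is integrable when $\omega$ is flat, and we have a tensor functor.

To prove it fully faithful, it suffices, by passing to internal Hom, to consider a flat $\omega$ and a vector $w$ killed by all $\partial_i+a_i$. Then $w'=dw+\omega w$ has entries in $\cN$, and $dw'+\omega\wedge w'=0$. Applying $\iota_1$ gives $\cL_1w'+a_1w'=0$. Hence $w'=0$ by (i).

Finally let $(a_i)$ be integrable, so that the $\nabla_i$ commute, and take $\omega=\sum a_i\,dx_i$. By \eqref{E:curvature}, $\Phi_i=\iota_i\Phi$ has entries in $\cN$, and
\[
\nabla_i\Phi_j-\nabla_j\Phi_i=-d\big(\partial_ia_j-\partial_ja_i+[a_i,a_j]\big)=0.
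\]
Choose $\Psi$ by (ii), and replace $\omega$ by $\omega-\Psi$. This leaves the $a_i$ unchanged and makes every $\iota_i\Phi$ zero. Now $\Phi$ has entries in $\bigwedge^2\cN\subseteq\cN\otimes\cN$. Applying $\iota_1$ to the Bianchi identity $d\Phi+[\omega,\Phi]=0$ gives $\nabla_1\Phi=0$. So $\Phi=0$ by (i), and $(a_i)$ comes from a flat $\omega$.
\end{proof}

It remains to find an $\fl$-field containing $F_0$ whose modules are the representations of $G$. We first achieve this up to twists by modules of rank one.

\begin{notation}\label{N:elementary}
For an $\fl$-field $K$ and $V\in\Rep(G)$, let $V_K=K\otimes_CV$, with $\fl$ acting on $V$ through $\fg$. A module of rank one is \emph{foreign} if it is not isomorphic to $\chi_K$ for any character $\chi$ of $G$. We call $K$ \emph{elementary} if it is algebraically closed and:
\begin{enumerate}
\item[(E1)] $H^i(G,V)\to H^i(K,V_K)$ is bijective for all $V$ and $i=0,1$;
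\item[(E2)] $H^i(K,L\otimes V_K)=0$ for all $V$, all foreign $L$ and $i=0,1$;
\item[(E3)] every nonzero module has a submodule $L\otimes V_K$ with $L$ of rank one and $V\neq0$.
\end{enumerate}
\end{notation}

An elementary field has constants $C$, by (E1). Every module over it is a direct sum of modules $L\otimes V_K$. Indeed, by (E3) and induction, a nonzero module is an extension of such a direct sum by one $L\otimes V_K$. The summands $L'\otimes V'_K$ with $L\otimes L'^{-1}$ foreign split off by (E2), and what remains is of the form $L\otimes V''_K$ by (E1).

Modules of rank one are given by closed forms in $\cA^1(K)$. Those which are not foreign are given by the forms $d\chi+dh/h$, where $h\in K^\times$ and $d\chi\in\fg^*$ is the differential of a character. These forms make up a $\mathbb Q$ subspace, because $K^\times$ and, by \eqref{E:shape}, the character group of $G$ are divisible.

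\begin{lemma}\label{L:base}
There is an elementary $\fl$-field containing $F_0$.
\end{lemma}

\begin{proof}
Write $G=U\rtimes G_r$ as in \eqref{E:shape}, and correspondingly $\fg=\fu\rtimes\fg_r$. The Lie algebra $\fl'=\fg_r\times\fa$ is both a subalgebra of $\fl$ and the quotient $\fl/\fu$. Let $\fg_r$ act on $C[G_r]$ by left invariant vector fields. Then $F_0\otimes C[G_r]$ is a Picard--Vessiot torsor over the $\fl'$-field $F_0$, since a rational function of $x$, $y$ and $G_r$ which is killed by $\fl'$ has zero differential. The group $G_r$ is projective, by Proposition \ref{P:projective}. So Theorem \ref{T:sections}(1) gives an $\fl'$-field $K\supseteq F_0$ for which $V\mapsto V_K$ is an equivalence from $\Rep(G_r)$ to the modules over $K$. As $G_r$ is connected, $K$ is algebraically closed.

Regard $K$ as an $\fl$-field, with $\fu$ acting trivially, and let $M$ be a module over it. For the action of $\fl'$ we have $M=V_K$ with $V\in\Rep(G_r)$. The ideal $\fu$ acts $K$ linearly on $M$, through a finite dimensional quotient $\overline\fu$ which we may take to be a representation of $G_r$. The resulting map $\overline\fu_K\to\End(M)$ commutes with $\fl'$. It therefore comes from a $G_r$ equivariant Lie homomorphism $\rho:\overline\fu\to\End(V)$. Thus $\Mod(K)$ is the category of such pairs $(V,\rho)$.

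Since $\overline\fu$ is nilpotent, $V$ is the direct sum of generalized weight spaces $V_\lambda$, for characters $\lambda$ of $\fu$. The connected group $G_r$ fixes each $\lambda$ that occurs and stabilizes $V_\lambda$. On $V_\lambda$ the action $\rho-\lambda$ is nilpotent, so it integrates to $U$ and makes $V_\lambda$ a representation of $G$. Hence $\Mod(K)$ is the category of representations of $G\times T(\Lambda_0)$, where $\Lambda_0$ is the group of continuous $G_r$ invariant characters of $\fu$. The foreign modules are the characters which are nontrivial on $T(\Lambda_0)$. Properties (E1)--(E3) follow, since $T(\Lambda_0)$ is diagonalizable.
\end{proof}

The next lemma removes the foreign modules one at a time.

\begin{lemma}\label{L:puiseux}
Let $K$ be elementary and $L$ a foreign module over $K$. There is an elementary $K'\supseteq K$ over which $L$ is trivial.
\end{lemma}

\begin{proof}
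Let $\theta$ be a closed form defining $L$. Let $\fl$ act on the Puiseux field $\widehat K=\bigcup_eK((t^{1/e}))$ by
\[
\xi\Big(\sum_qc_qt^q\Big)=\sum_q\big(\xi c_q+q\,\theta(\xi)c_q\big)t^q,
\]
and let $K'$ be the subfield of elements annihilated by an open ideal. It is the union of the $\fl$ stable subfields $K^{\fn}((t^{1/e}))$, where $\fn$ runs over the sufficiently small open ideals and $K^\fn$ is the subfield of $K$ annihilated by $\fn$. The fields $K^\fn$ and $K'$ are algebraically closed, being algebraically closed in $K$ and $\widehat K$ respectively. Write $L^q$ for the module $Kt^q$ over $K$. It is foreign for $q\neq0$ and trivial over $K'$, and $L^1\cong L$.

Let $v$ be the $t$-adic valuation, extended to forms and matrices by taking minima. The action of $\fl$ does not decrease $v$. We will use the following observation without comment. If a vector $z$ over $\widehat K$ satisfies $dz+\omega z=w$, with $\omega$ and $w$ over $\cA^1(K')$, then $z$ has entries in $K'$. Indeed, it is annihilated by any open ideal on which $\omega$ and $w$ vanish.

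\smallskip
\emph{Proof of} (E1). Let $M$ be a module over $K$. The differential of the complex of $K'\otimes M$ acts on the coefficient of $t^q$ as the differential of the complex of $M\otimes L^q$. So we can solve coefficient by coefficient, and we obtain:
\begin{enumerate}
\item[$(*)$] If $H^0$ and $H^1$ of $M\otimes L^q$ vanish for all $q\neq0$, then the map $H^i(K,M)\to H^i(K',K'\otimes M)$ is bijective for $i=0,1$.
\end{enumerate}
Taking $M=V_K$ proves (E1) for $K'$.

\smallskip
\emph{Proof of} (E2). Let $L'$ be foreign over $K'$, given by the closed form $\varphi=\sum\varphi_qt^q$. Each $\varphi_q$ is a $1$-cocycle for $L^q$, hence a coboundary when $q\neq0$. So the sum of the terms with $q>0$ is $dc$ for some $c\in K'$ with $v(c)>0$. Changing the basis of $L'$ by $\exp(-c)$ removes these terms.

Suppose that now $v(\varphi)\geq0$. Then $L'$ comes from a module $L_0$ over $K$, and $L_0\otimes L^q$ is foreign for every $q$, because $L'$ is. The required vanishing follows from $(*)$.

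Otherwise choose $\xi\in\fl$ with $v(\varphi(\xi))<0$. The complex of $L'\otimes V_{K'}$ is the union of the subcomplexes $K^\fn((t^{1/e}))\otimes V\otimes\bigwedge^\bullet(\fl/\fn)^*$, for $\fn$ small and $e$ sufficiently divisible. On each of them, the Lie derivative along $\xi$ is the sum of multiplication by $\varphi(\xi)$ and an operator which does not decrease $v$. By completeness it is bijective. By Cartan's formula it is homotopic to zero. So the complex is acyclic.

\smallskip
\emph{Proof of} (E3). It suffices to treat a simple module $M$ over $K'$, say of rank $n$. The trace of a flat matrix is closed. So after twisting by a module of rank one, we may assume that $\tr\omega=0$ in some basis. In every other basis $\tr\omega$ has the form $dh/h$, and hence $v(\tr\omega)\geq0$.

We claim that $v(\omega)\geq0$ in a suitable basis. After replacing $t$ by a root, we may assume that $M=K'\otimes_EM_E$, where $E=k((t))$, $k=K^\fn$, and $M_E$ is a module over $E$ annihilated by $\fn$. Consider the bases of $M$ of the form $(t^{u_i}b_i)$, where $(b_i)$ is a basis of $M_E$ and $u\in\mathbb Q^n$. If $\omega$ is the matrix for $(b_i)$, then the matrix for $(t^{u_i}b_i)$ has pole order
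\[
\max\Big(0,\ \max_{i,j}\big(u_i-u_j-v(\omega_{ij})\big)\Big).
\]
A system of inequalities $u_j-u_i\geq w_{ij}$ is solvable exactly when the sum of the $w_{ij}$ around every simple cycle is at most $0$. So for fixed $(b_i)$, the minimum of the pole order over $u$ is attained, and it is either $0$ or the mean of the integers $-v(\omega_{ij})$ around a cycle of length at most $n$. It thus lies in $\frac1{n!}\mathbb Z_{\geq0}$. Hence some basis of the above form has the least possible pole order $s$. From now on $\omega$ denotes its matrix.

Suppose $s>0$, and let $\beta$ be the coefficient of $t^{-s}$ in $\omega$. The coefficient of $t^{-2s}$ in the flatness equation gives $\beta\wedge\beta=0$. So the matrices $\beta(\xi)$ over $k$ commute. They also have trace zero. Grade $k^n$ by giving the $i$th basis vector the degree $u_i\in\mathbb Q/\mathbb Z$. Then all $\beta(\xi)$ are homogeneous of degree $s$.

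If they were all nilpotent, they would be strictly upper triangular in some homogeneous basis of $k^n$. By homogeneity, the corresponding basis of $M$ is again of the form $(t^{u_i}b_i)$. Replacing each $u_i$ by $u_i+i\epsilon$, with $\epsilon>0$ small, would then lower the pole order. This contradicts the choice of $s$.

So some $\beta(\xi)$ has at least two distinct eigenvalues. After a change of basis over $k$, it is block diagonal, with two blocks having no common eigenvalue. Then $\ad\beta(\xi)$ is bijective on off-diagonal matrices. If the off-diagonal part of $\omega(\xi)$ has leading term $Z_1t^r$, where $r>-s$, this term is removed by the change of basis $1+Z_2t^{r+s}$ with $[\beta(\xi),Z_2]=-Z_1$. These changes converge in a fixed field $k((t^{1/e}))$. So we may assume that $\omega(\xi)$ is block diagonal, with the same leading term.

Let $\omega'$ be the off-diagonal part of $\omega$. Flatness gives, for all $\eta\in\fl$,
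\[
\xi\,\omega'(\eta)+[\omega(\xi),\omega'(\eta)]=\omega'([\xi,\eta]).
\]
If $\omega'\neq0$, choose $\eta$ with $v(\omega'(\eta))=v(\omega')$. The commutator then has valuation $v(\omega')-s$, while the other two terms have valuation at least $v(\omega')$. This is impossible. So $\omega'=0$ and $M$ is decomposable, contrary to its simplicity. This proves the claim.

Now let $v(\omega)\geq0$. The constant term of $\omega$ is flat and defines a module $M_0=\bigoplus_jL_j\otimes(V_j)_K$ over $K$, with all $V_j\neq0$. The closed forms modulo those which are not foreign form a $\mathbb Q$ vector space, in which the class of $\theta$ is nonzero. Order it partially, by declaring the positive rational multiples of that class to be positive. Number the summands so that the class of $L_1$ is minimal among those of the $L_j$. Then $L_j\otimes L^q\otimes L_1^{-1}$ is foreign for all $j$ and all $q>0$. Put $M_1=L_1\otimes(V_1)_K$, with connection matrix $\omega_1$. By (E2) for $K$,
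\[
H^1\big(K,\Hom(M_1,M_0)\otimes L^q\big)=0\qquad(q>0).
\]
We solve $dZ+\omega Z-Z\omega_1=0$ by a series $Z=\sum_{q\geq0}Z_qt^q$, where $Z_0$ is the inclusion of $M_1$ in $M_0$. Fix $e$ such that all exponents in $\omega$ lie in $\frac1e\mathbb Z$. For a partial solution the left side is a cocycle, of valuation $q\in\frac1e\mathbb Z_{>0}$ if it is nonzero. Its leading coefficient is a cocycle for $\Hom(M_1,M_0)\otimes L^q$, so it can be removed by a choice of $Z_q$. The limit $Z$ is an embedding of $L_1\otimes(V_1)_{K'}$ in $M$. This proves (E3).
\end{proof}

\begin{theorem}\label{T:partial}
Let $m\geq2$. For a connected proalgebraic group $G$ the following are equivalent:
\begin{enumerate}
\item $G$ is simply connected;
\item $G\cong\Pi(F)$ for a field $F$ with $m$ commuting derivations and constants $C$;
\item $G$ is isomorphic to the identity component of $\Pi(F)$ for such a field $F$.
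\end{enumerate}
\end{theorem}

\begin{proof}
Clearly (2) implies (3), and (3) implies (1) by Proposition \ref{P:necessary}. Assume (1).

The union of a chain of elementary fields is elementary. Indeed, each module is defined at some stage, cohomology commutes with directed unions, and a module which is foreign over the union is foreign at every stage where it is defined. Start with the field $K$ of Lemma \ref{L:base}. Well order its modules of rank one, and apply Lemma \ref{L:puiseux} to each one that is still foreign when it is reached. This gives an elementary $K^{(1)}\supseteq K$ over which none of them is foreign. Repeat, and let $F=\bigcup_nK^{(n)}$.

The field $F$ is elementary and has no foreign modules. So every module is of the form $V_F$, and by (E1) the functor $V\mapsto V_F$ is a tensor equivalence $\Rep(G)\to\Mod(F)$. By Proposition \ref{P:generic}, $F_\Delta$ has constants $C$ and $\Pi(F_\Delta)\cong G$.
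\end{proof}

\begin{corollary}\label{C:unipotent}
Let $m\geq2$. Every prounipotent group is the absolute differential Galois group of a field with $m$ commuting derivations and constants $C$. An algebraic group is such an absolute group if and only if it is the semidirect product of a unipotent group and a connected, simply connected semisimple group.
\end{corollary}

\begin{proof}
Combine Theorem \ref{T:partial} with \eqref{E:shape} and, for the second assertion, the Artin--Schreier theorem.
\end{proof}

Theorems \ref{T:ordinary} and \ref{T:partial} might suggest that for $m\geq2$ any semidirect product of a simply connected group and an absolute Galois group occurs. This is false, even for $\widehat{\mathbb Z}=\Gal(C((t)))$.

\begin{proposition}\label{P:example}
Let a generator $\sigma$ of $\widehat{\mathbb Z}$ act on $\mathbb G_a^2$ by $-1$. Then $\mathbb G_a^2\rtimes\widehat{\mathbb Z}$ is not $\Pi(F)$ for any field $F$ with finitely many commuting derivations and constants $C$.
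\end{proposition}

\begin{proof}
Suppose it is. Then $H^1(\overline F,\overline F)=\Hom(\mathbb G_a^2,\mathbb G_a)$ has dimension two, and $\sigma$ acts on it by $-1$. By averaging, we can represent a basis by closed forms $\lambda,\mu$ with $\sigma\lambda=-\lambda$ and $\sigma\mu=-\mu$. Modules of rank one over $\overline F$ are trivial, so $\lambda=da/a$ and $\mu=db/b$ with $a,b\in\overline F^\times$. The elements $a\,\sigma(a)$ and $b\,\sigma(b)$ are constants. After scaling, $\sigma(a)=a^{-1}$ and $\sigma(b)=b^{-1}$.

Write $[h]$ for the class of $dh/h$. For $h\in\{a,b,ab\}$ we have $\sigma(1-h)=-(1-h)/h$. Hence $-[1-h]=[1-h]-[h]$, that is, $[1-h]=\frac12[h]$. Put
\[
x=\frac{1-a}{1-ab},\qquad\text{so that}\qquad 1-x=\frac{a(1-b)}{1-ab}.
\]
Then $[x]=-\frac12[b]$ and $[1-x]=\frac12[a]$. Since $dx\wedge d(1-x)=0$, it follows that $\lambda\wedge\mu=d\gamma$ for some $\gamma\in\cA^1(\overline F)$. The matrix
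\[
\begin{pmatrix}0&\lambda&-\gamma\\0&0&\mu\\0&0&0\end{pmatrix}
\]
is therefore flat. It defines a homomorphism from $\Pi(\overline F)=\mathbb G_a^2$ to the Heisenberg group which is onto modulo the centre. No commutative subgroup of the Heisenberg group has this property.
\end{proof}

\section{Simply Connected and Projective Groups}\label{S:groups}

This section supplies the group theory used above, and does not depend on the preceding sections. We use two published results. A proalgebraic group is the semidirect product of its prounipotent radical and a proreductive subgroup \cite{hm}. A prounipotent group $U$ is free if and only if $H^2(U,C)=0$ \cite[Theorem 2.9]{ml}.

\begin{proposition}\label{P:simply}
For a connected proalgebraic group $P$ the following are equivalent:
\begin{enumerate}
\item $P$ is simply connected;
\item homomorphisms from $P$ lift along isogenies of connected algebraic groups;
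\item $P$ has the form \eqref{E:shape}.
\end{enumerate}
The lifts in {\rm(2)} are unique.
\end{proposition}

\begin{proof}
Given $P\to B$ and an isogeny $A\to B$, the identity component of $P\times_BA$ maps onto $P$ with finite kernel. So (1) implies (2). Two lifts differ by a morphism from $P$ to a finite group, and hence agree. Conversely, let $P'\to P$ be a surjection with $P'$ connected and finite kernel $Z$. Choose an algebraic quotient $A$ of $P'$ in which $Z$ embeds. Then $P'=P\times_{A/Z}A$. If (2) holds, this extension splits, and connectedness gives $Z=1$.

A surjection with finite kernel is an isomorphism on prounipotent radicals. So in comparing (1) and (3) we may assume that $P$ is proreductive. For each algebraic quotient $B$ of $P$, let $\widetilde B$ be the product of $T(\Hom(B,\mathbb G_m)\otimes\mathbb Q)$ and the simply connected cover of $[B,B]$. It maps onto $B$ with profinite central kernel, and it is functorial for surjections. In the limit we get a surjection $\widetilde P\to P$ with profinite central kernel, where $\widetilde P$ has the form $T(\Lambda)\times\prod S_i$. If the kernel is nontrivial, dividing $\widetilde P$ by a proper open subgroup of it contradicts (1). So (1) implies (3). If (3) holds, then $\widetilde P=P$. A surjection $P'\to P$ with connected source and finite kernel induces an isomorphism $\widetilde{P'}\to\widetilde P$, and so is an isomorphism.
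\end{proof}

\begin{proposition}\label{P:lifting}
Let $G=P\rtimes\Gamma$, where $\Gamma$ is profinite and $P$ is connected and simply connected, with free prounipotent radical $U$. Let $\alpha:A\to B$ be a surjection of algebraic groups, and let $f:G\to B$ and $s:\Gamma\to A$ be homomorphisms with $\alpha\circ s=f|_\Gamma$. Then $s$ extends to a homomorphism $\phi:G\to A$ with $\alpha\circ\phi=f$.
\end{proposition}

\begin{proof}
Filter $N=\ker\alpha$ by its unipotent radical and the derived series of that radical. This reduces us to the cases where $N$ is a vector group or has reductive identity component.

Let $N$ be a vector group. Then $H^2(U,N)=0$, since $N$ has a filtration with trivial $U$ modules as quotients. The group $G/U$ is linearly reductive, so $H^2(G,N)=0$. The extension $G\times_BA$ of $G$ by $N$ splits as a scheme, because $G$ is affine, and hence it splits as a group. So $f$ has a lift. Its restriction to $\Gamma$ differs from $s$ by a cocycle. Since $H^1(\Gamma,N)=0$, conjugating the lift by an element of $N$ makes it extend $s$.

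Let $N^0$ be reductive. Then $N$ embeds in the quotient $\overline A$ of $A$ by its unipotent radical. By complete reducibility, the connected centre of $\overline A^0$ has a subtorus which is normal in $\overline A$ and complementary, up to isogeny, to the connected centre of $N^0$. Multiply this subtorus by the almost simple factors of $\overline A^0$ not contained in $N$, and let $Z$ be the preimage of the product in $A$. Then $Z$ is connected and normal in $A$, and $Z\to B^0$ is an isogeny. By Proposition \ref{P:simply}, $f|_P$ has a unique lift $\phi_0:P\to Z$. For $\gamma\in\Gamma$, the map $p\mapsto s(\gamma)^{-1}\phi_0(\gamma p\gamma^{-1})s(\gamma)$ is another such lift, so it equals $\phi_0$. Hence $\phi(p\gamma)=\phi_0(p)s(\gamma)$ is the required homomorphism.
\end{proof}

\begin{proposition}\label{P:projective}
A connected proalgebraic group $P$ is projective if and only if it is simply connected and its prounipotent radical $U$ is free.
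\end{proposition}

\begin{proof}
Sufficiency is Proposition \ref{P:lifting} with $\Gamma=1$. If $P$ is projective, it is simply connected by Proposition \ref{P:simply}. Also every extension of $P$ by a representation $V$ splits, so $H^2(P,V)=0$. By passing to direct limits, the same holds for all rational $P$ modules. Shapiro's lemma now gives $H^2(U,C)=H^2(P,C[P/U])=0$, so $U$ is free.
\end{proof}

\begin{thebibliography}{99}

\bibitem{amt} K. Amano, A. Masuoka and M. Takeuchi, \emph{Hopf algebraic approach to Picard--Vessiot theory}, Handbook of Algebra, Vol. 6, Elsevier, 2009, 127--171.

\bibitem{bhhw1} A. Bachmayr, D. Harbater, J. Hartmann and M. Wibmer, \emph{Free differential Galois groups}, Trans. Amer. Math. Soc. \textbf{374} (2021); arXiv:1904.07806.

\bibitem{bhhw2} A. Bachmayr, D. Harbater, J. Hartmann and M. Wibmer, \emph{The differential Galois group of the rational function field}, Adv. Math. \textbf{381} (2021); arXiv:2004.05906.

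\bibitem{blmm} H. Bass, A. Lubotzky, A. R. Magid and S. Mozes, \emph{The proalgebraic completion of rigid groups}, Geom. Dedicata \textbf{95} (2002), 19--58.

\bibitem{bw} J. Bell and M. Wibmer, \emph{A Gasch\"utz Lemma for linear algebraic groups with applications to the Riemann--Hilbert correspondence}, arXiv:2610.38919.

\bibitem{bs} A. Borel and J.-P. Serre, \emph{Th\'eor\`emes de finitude en cohomologie galoisienne}, Comment. Math. Helv. \textbf{39} (1964), 111--164.

\bibitem{cgr} V. Chernousov, P. Gille and Z. Reichstein, \emph{Resolving $G$-torsors by abelian base extensions}, J. Algebra \textbf{296} (2006), 561--581.

\bibitem{fw} R. Feng and M. Wibmer, \emph{Differential Galois groups, specializations and Matzat's conjecture}, Mem. Amer. Math. Soc.; arXiv:2209.01581.

\bibitem{g} L. Goldman, \emph{Specialization and Picard--Vessiot theory}, Trans. Amer. Math. Soc. \textbf{85} (1957), 327--356.

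\bibitem{hm} G. Hochschild and G. D. Mostow, \emph{Pro-affine algebraic groups}, Amer. J. Math. \textbf{91} (1969), 1127--1140.

\bibitem{k} J. Kovacic, \emph{The inverse problem in the Galois theory of differential fields}, Ann. of Math. (2) \textbf{89} (1969), 583--608.

\bibitem{ld} A. Lubotzky and L. van den Dries, \emph{Subgroups of free profinite groups and large subfields of $\widetilde{\mathbb Q}$}, Israel J. Math. \textbf{39} (1981), 25--45.

\bibitem{ml} A. Lubotzky and A. R. Magid, \emph{Cohomology of unipotent and prounipotent groups}, J. Algebra \textbf{74} (1982), 76--95.

\bibitem{mag} A. R. Magid, \emph{The differential Galois group of the maximal prounipotent extension is free}, Proc. Amer. Math. Soc., doi:10.1090/proc/15740; arXiv:2001.09506.

\bibitem{mar} M. Marvan, \emph{On zero-curvature representations of partial differential equations}, Differential Geometry and its Applications (Opava, 1992), Silesian Univ., Opava, 1993, 103--122.

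\bibitem{ps} M. van der Put and M. F. Singer, \emph{Galois Theory of Linear Differential Equations}, Grundlehren Math. Wiss. 328, Springer, 2003.

\bibitem{v} A. M. Vinogradov, \emph{The $\mathcal C$-spectral sequence, Lagrangian formalism, and conservation laws. I, II}, J. Math. Anal. Appl. \textbf{100} (1984), 1--129.

\bibitem{w} M. Wibmer, \emph{Free proalgebraic groups}, \'Epijournal G\'eom. Alg\'ebrique \textbf{4} (2020), Article 1.

\end{thebibliography}

\end{document}
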